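\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.05in]{geometry}
\usepackage{microtype}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Sec}{\operatorname{Sec}}
\newcommand{\II}{\operatorname{II}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The optimal constant in Escobar's Steklov inequality in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a compact manifold of dimension $n\ge3$ with nonnegative Ricci curvature and boundary principal curvatures at least $1$ has first nonzero Steklov eigenvalue greater than $(3n-2)/(4n-4)$. This constant is optimal in every dimension, already among metrics of positive Ricci curvature on the ball. In dimension three it equals $7/8$. This solves a problem posed by Girouard and H\'eli\`ere.
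\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Throughout, $(M^n,g)$ is a smooth compact connected Riemannian manifold with boundary $\partial M\neq\emptyset$ and outward unit normal $\nu$. Its Steklov eigenvalues $0=\sigma_0<\sigma_1\le\sigma_2\le\cdots$ are the numbers $\sigma$ for which
\[
 \Delta u=0\quad\text{in }M,\qquad \partial_\nu u=\sigma u\quad\text{on }\partial M
\]
has a nonzero solution. The eigenvalue $\sigma_1$ is the minimum of $\int_M|\nabla u|^2/\int_{\partial M}u^2$ over functions with zero boundary mean. We refer to \cite{CGGS} for a survey. The second fundamental form is $\II(X,Y)=g(\nabla_X\nu,Y)$.

Escobar \cite{Escobar1997} showed that the hypotheses
\begin{equation}\label{eq:hyp}
 \Ric_g\ge0,\qquad \II\ge c\,g_{\partial M},\qquad c>0,
\end{equation}
give $\sigma_1\ge c$ for $n=2$, extending a theorem of Payne \cite{Payne}, and $\sigma_1>c/2$ for $n\ge3$. In \cite{Escobar1999} he conjectured that $\sigma_1\ge c$ in all dimensions. Xia and Xiong \cite{XiaXiong} confirmed this when $\Sec_g\ge0$. Duncan and Kumar \cite{DuncanKumar} and Liu and Yang \cite{LiuYang} improved the bound $c/2$ by amounts that depend on further curvature information.

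The conjecture was recently disproved by small perturbations of the Euclidean ball. Girouard and H\'eli\`ere \cite{GH} found a polynomial perturbation for $n=3$. Sun, Wang, and Wang \cite{SWW} independently found conformal ones; the current version of their paper treats $n\ge100$, while \cite{GH} quotes their result for all $n\ge3$. Girouard and H\'eli\`ere then posed the problem of computing
\[
 \beta_n=\inf\{\sigma_1(M^n,g):\ \Ric_g\ge0,\ \II\ge g_{\partial M}\},
\]
as well as the same infimum over metrics on the closed ball $B^n$, and asked whether $\beta_n=1/2$.

\subsection{Main result}

We compute both infima in every dimension.

\begin{theorem}\label{thm:main}
Let $n\ge3$.
\begin{enumerate}
\item[(i)] Every $(M^n,g)$ satisfying \eqref{eq:hyp} has
\[
 \sigma_1(M,g)>\frac{3n-2}{4(n-1)}\,c.
\]
\item[(ii)] For every $\beta>\frac{3n-2}{4(n-1)}$ there is a smooth metric $g$ on $B^n$ with
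\[
 \Ric_g>0,\qquad \II\ge g_{\partial B^n},\qquad \sigma_1(B^n,g)<\beta.
\]
\end{enumerate}
Hence $\beta_n=\frac{3n-2}{4(n-1)}$, and the infimum is not attained. In particular $\beta_3=7/8$, and the best constant valid in all dimensions is $3/4$.
\end{theorem}

Sections~\ref{sec:formulas}--\ref{sec:1d} contain the estimates for (i). The metrics in (ii) are given in Sections~\ref{sec:balls} and~\ref{sec:profile}, see \eqref{eq:metric} and \eqref{eq:model}.

\begin{remark}\label{rem:method}
Escobar's bound comes from Reilly's formula \cite{Reilly} applied to the eigenfunction. We apply a weighted Reilly formula to the solution $f$ of an auxiliary Neumann problem instead. Proving Poincar\'e inequalities by such a duality is a known method, developed for manifolds with boundary by Kolesnikov and Milman \cite{KM}. Combining weighted Bochner formulas with a Pohozaev-type identity, using weights that depend on the distance to $\partial M$, is the approach of Xia and Xiong \cite{XiaXiong}. They need $\Sec_g\ge0$ to control the Hessian of the distance function. Our identities couple $f$ to a harmonic function in such a way that this Hessian does not appear. The data of the Neumann problem are chosen separately on each normal geodesic, and this reduces (i) to an inequality in one variable.

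Unlike the examples of \cite{GH,SWW}, the balls in (ii) are far from the Euclidean ball. After rescaling, they collapse to an interval.
\end{remark}

\subsection{A free-boundary consequence}

Fraser and Li \cite{FraserLi} proved that, if $M$ is orientable and satisfies \eqref{eq:hyp}, then $\sigma_1(\Sigma)\ge c/2$ for each properly embedded orientable free-boundary minimal hypersurface $\Sigma\subset M$. By \cite{GH}, the constant $c/2$ cannot be raised to $c$. Our construction shows that in dimension three it cannot be raised at all.

\begin{proposition}\label{prop:FL}
For every $\beta>1/2$ there is a smooth metric on $B^3$ with $\Ric>0$ and $\II\ge g_{\partial B^3}$ which admits a properly embedded totally geodesic free-boundary disk $\Sigma$ with $\sigma_1(\Sigma)<\beta$.
\end{proposition}

\subsection{Open problem}

With the normalization $c=1$, the inradius of our examples tends to zero as $\sigma_1\to\beta_n$. Must this happen along every minimizing sequence when $n\ge3$? If so, one would like to know the sharp lower bound for $\sigma_1-\beta_n$ in terms of the inradius.

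\section{Integral formulas along normal geodesics}\label{sec:formulas}

In Sections~\ref{sec:formulas}--\ref{sec:1d} we assume that $n\ge3$ and that \eqref{eq:hyp} holds with $c=1$. Let $t$ be the distance to $\partial M$. By a theorem of Kasue \cite{Kasue} (see also \cite{Li}), nonnegative Ricci curvature and boundary mean curvature at least $n-1$ imply $\max t\le1$, with equality only for the Euclidean unit ball. That ball has $\sigma_1=1$, so we also assume $\max t<1$. Set
\[
 m=n-1,\qquad \mu=\frac{m-1}{m},\qquad r=1-t,\qquad s=-\log r.
\]

For $y\in\partial M$, let $\gamma_y:[0,\ell(y)]\to M$ be the inward normal geodesic up to its cut point. The function $\ell$ is positive and continuous, the cut locus has measure zero, and
\begin{equation}\label{eq:polar}
 \int_MF=\int_{\partial M}\int_0^{\ell(y)}F(\gamma_y(t))\,J_y(t)\,dt\,dA(y).
\end{equation}
We usually omit $y$. The Jacobian $J$ is smooth on $[0,\ell]$, positive on $[0,\ell)$, and $J(0)=1$. A prime denotes the covariant derivative along $\gamma_y$.

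The function $H=-J'/J$ satisfies $H(0)\ge m$ and the Riccati inequality $H'\ge H^2/m$. This gives the Heintze--Karcher estimate \cite{HK} $-J'\ge mJ/r$. Therefore
\[
 d\omega=-J'\,dt+J(\ell)\,\delta_\ell
\]
is a probability measure on $(0,\ell]$, and for $t<\ell$ and Lipschitz $\Phi$ we have
\begin{equation}\label{eq:omega}
 \omega\bigl((t,\ell]\bigr)=J(t),\qquad
 d\omega\ge\frac mr\,J\,dt,\qquad
 \int\Phi\,d\omega=\Phi(0)+\int_0^\ell\Phi'J\,dt.
\end{equation}
The last two properties imply
\begin{equation}\label{eq:ray}
 \Phi(0)+\int_0^\ell\Bigl(\Phi'-\frac{\Phi}{r}\Bigr)J\,dt\ge\mu\int\Phi\,d\omega
 \qquad\text{if }\Phi\ge0.
\end{equation}

Let $u\in C^\infty(M)$ be harmonic, and let $f\in C^\infty(M)$ satisfy $\partial_\nu f=0$. Away from the cut locus put $N=\nabla t$ and decompose
\[
 \nabla u=u'N+V,\qquad r\nabla f=\xi N+Y,\qquad V,Y\perp N.
\]
Let $\theta$ be the trace of $r\nabla^2f$ on $N^\perp$. Since $N'=0$ and $r'=-1$,
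\begin{equation}\label{eq:hess}
 r\nabla_N\nabla f=\Bigl(\xi'+\frac\xi r\Bigr)N+Y'+\frac Yr,\qquad
 r\Delta f=\xi'+\frac\xi r+\theta,\qquad
 \dv(r\nabla f)=\xi'+\theta.
\end{equation}
All these quantities are bounded on $M$ and smooth along each $\gamma_y$, and $\xi(0)=0$.

\begin{lemma}\label{lem:four}
Let $\Gamma=\Gamma(t)$ be smooth on $[0,1)$ with $\Gamma(0)=0$, and put $\zeta(t)=\int_0^tr\Gamma^2$. Then
\begin{align}
 \int_{\partial M}|Y|^2+\int_M\Bigl(2|Y'|^2+\frac2r\ip{Y}{Y'}-2\xi'\theta-\mu\theta^2\Bigr)&\le0,\label{eq:A}\\
 \int_M\Bigl(\Gamma'\ip YV+(\Gamma'u\xi)'+\Gamma'u\theta\Bigr)&=0,\label{eq:B}\\
 \int_M\Gamma\Bigl(\ip{Y'+Y/r}{V}-\ip{Y}{V'}-\xi u''-u'\theta\Bigr)&=0,\label{eq:C}\\
 \int_M\Bigl(r\Gamma^2\bigl(|V|^2+u'^2\bigr)'+\frac{2(m+1)}m\,\zeta u''^2\Bigr)&\le0.\label{eq:D}
\end{align}
\end{lemma}

\begin{proof}
In each case we apply the divergence theorem to a Lipschitz vector field, so the cut locus makes no contribution. Write $X=\nabla f$ and $U=\nabla u$.

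The field $Z=\nabla_XX-(\Delta f)X$ has $\dv Z=|\nabla^2f|^2-(\Delta f)^2+\Ric(X,X)$. On $\partial M$ the field $X=Y$ is tangent, so $\ip Z\nu=-\II(X,X)\le-|Y|^2$. The restriction of $r\nabla^2f$ to $N^\perp$ has squared norm at least $\theta^2/m$. Hence \eqref{eq:hess} gives
\begin{align*}
 r^2\dv Z&\ge2|Y'+Y/r|^2-2(\xi'+\xi/r)\theta-\mu\theta^2,\\
 \ip{\nabla r^2}{Z}&=-\frac2r\bigl(\ip{Y}{Y'+Y/r}-\xi\theta\bigr).
\end{align*}
Integrating $\dv(r^2Z)$ proves \eqref{eq:A}.

The integrand in \eqref{eq:B} is the divergence of $\Gamma'u\,r\nabla f$, which is tangent to $\partial M$.

Since $\dv[U,X]=U(\Delta f)-X(\Delta u)$ and $\Delta u=0$, the field $Z_1=[U,X]-(\Delta f)U$ is divergence free. Thus $\int_M\ip{\nabla\chi}{Z_1}=0$ for the function $\chi(t)=\int_0^tr\Gamma$, which vanishes on $\partial M$. This is \eqref{eq:C}, because
\[
 r\ip{N}{Z_1}=r\bigl(\ip{X'}{U}-\ip{X}{U'}-u'\Delta f\bigr)
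 =\ip{Y'+Y/r}{V}-\ip{Y}{V'}-\xi u''-u'\theta.
\]

Finally, $\nabla^2u$ is trace free and $u''=\nabla^2u(N,N)$. Bochner's formula therefore gives $\Delta|U|^2\ge2|\nabla^2u|^2\ge\frac{2(m+1)}mu''^2$. Multiplying by $\zeta\ge0$ and integrating by parts proves \eqref{eq:D}.
\end{proof}

\section{The auxiliary Neumann problem}\label{sec:neumann}

We now choose $f$ so that it drops out of a suitable combination of these formulas. On each normal geodesic define $\eta=\eta_\Gamma[u]$ by
\begin{equation}\label{eq:eta}
 \eta(t)J(t)=\int_{(t,\ell]}\Gamma'u\,d\omega+\int_t^\ell\Gamma u''J,
 \qquad 0\le t<\ell.
\end{equation}
By \eqref{eq:omega} and the monotonicity of $J$, this is a bounded measurable function on $M$. It depends linearly on $u$. Fubini's theorem shows that for Lipschitz $\phi$ with $\phi(0)=0$,
\begin{equation}\label{eq:dual}
 \int_0^\ell\phi'\eta J\,dt=\int\phi\,\Gamma'u\,d\omega+\int_0^\ell\phi\,\Gamma u''J\,dt.
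\end{equation}
Define a function on $M$ and a function on $\partial M$ by
\begin{align*}
 D_\Gamma[u]&=-(\Gamma u)'-\frac{\eta}{m},\\
 I_\Gamma[u]&=\int(\Gamma^2)'u^2\,d\omega
 +\int_0^\ell\Bigl(2\Gamma^2uu''+r(\Gamma^2u'^2)'+\frac{2(m+1)}m\zeta u''^2-\mu\eta^2\Bigr)J\,dt.
\end{align*}

\begin{lemma}\label{lem:master}
Let $\Gamma$ be as in Lemma~\ref{lem:four}. If $u$ is harmonic and $\int_MD_\Gamma[u]=0$, then
\[
 \int_Mr(\Gamma^2)'|\nabla u|^2\ge\int_{\partial M}I_\Gamma[u].
\]
\end{lemma}

\begin{proof}
Let $f$ be any smooth function with $\partial_\nu f=0$, and put $E=\dv(r\nabla f)-D_\Gamma[u]$. Add \eqref{eq:A}--\eqref{eq:D} with coefficients $1,-2,2,1$, and then add $\int_Mr(\Gamma^2)'|\nabla u|^2$ to both sides. The result is
\begin{equation}\label{eq:sum}
 \int_Mr(\Gamma^2)'|\nabla u|^2\ge\int_{\partial M}|Y|^2
 +\int_M\Bigl(\mathcal T+\mathcal N+r(\Gamma^2u'^2)'+\frac{2(m+1)}m\zeta u''^2\Bigr),
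\end{equation}
where
\begin{align*}
 \mathcal T&=2|Y'|^2+\frac2r\ip{Y}{Y'}-2\Gamma'\ip YV+2\Gamma\ip{Y'+Y/r}{V}-2\Gamma\ip{Y}{V'}+r(\Gamma^2|V|^2)',\\
 \mathcal N&=-2\xi'\theta-\mu\theta^2-2(\Gamma u)'\theta-2(\Gamma'u\xi)'-2\Gamma\xi u''.
\end{align*}
We estimate these two terms on each normal geodesic.

With $\Phi=|Y-r\Gamma V|^2/r$, expansion gives the identity
\[
 \mathcal T=2|Y'+\Gamma V|^2+\Phi'-\frac\Phi r.
\]
Since $\Phi(0)=|Y(0)|^2$, it follows from \eqref{eq:ray} that
\begin{equation}\label{eq:T}
 |Y(0)|^2+\int_0^\ell\mathcal TJ\,dt\ge0.
\end{equation}

By \eqref{eq:omega} and \eqref{eq:dual} with $\phi=\xi$, the last two terms of $\mathcal N$ together have the same integral against $J\,dt$ as $-2\xi'\eta$. By \eqref{eq:hess} we have $\xi'=E-\theta-(\Gamma u)'-(1-\mu)\eta$, and so
\begin{align*}
 -2\xi'(\theta+\eta)-\mu\theta^2-2(\Gamma u)'\theta
 &=(2-\mu)(\theta+\eta)^2-2E(\theta+\eta)+2(\Gamma u)'\eta-\mu\eta^2\\
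 &\ge-E^2+2(\Gamma u)'\eta-\mu\eta^2.
\end{align*}
Using \eqref{eq:dual} again, now with $\phi=\Gamma u$, we obtain
\begin{equation}\label{eq:N}
 \int_0^\ell\mathcal NJ\,dt\ge\int(\Gamma^2)'u^2\,d\omega+\int_0^\ell\bigl(2\Gamma^2uu''-\mu\eta^2-E^2\bigr)J\,dt.
\end{equation}
In view of \eqref{eq:polar}, the estimates \eqref{eq:sum}--\eqref{eq:N} prove the lemma up to the error $\int_ME^2$.

It remains to make this error arbitrarily small. The coefficient $r$ is positive and Lipschitz, and $D_\Gamma[u]$ has mean zero. Thus $\dv(r\nabla f_*)=D_\Gamma[u]$ has a weak solution $f_*\in H^1(M)$ with Neumann boundary condition. Dividing test functions by $r$ shows that $f_*$ is a weak Neumann solution of $\Delta f_*=F$, where
\[
 F=\bigl(D_\Gamma[u]-\ip{\nabla r}{\nabla f_*}\bigr)/r\in L^2(M).
\]
In particular $\int_MF=0$. Approximate $F$ in $L^2$ by smooth functions $F_j$ of mean zero, and solve $\Delta f_j=F_j$, $\partial_\nu f_j=0$. Then $f_j$ is smooth and $\nabla f_j\to\nabla f_*$ in $L^2$. Consequently $\dv(r\nabla f_j)\to D_\Gamma[u]$ in $L^2$.
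\end{proof}

From now on we use the weight for which $r(\Gamma^2)'=4$, namely
\begin{equation}\label{eq:Gamma}
 \Gamma=2\sqrt s,\qquad \Gamma'=\frac1{r\sqrt s},\qquad \zeta=\int_0^t4rs=r^2\bigl(e^{2s}-1-2s\bigr).
\end{equation}
It is singular at $t=0$. However, on a fixed collar of $\partial M$ we have $J\ge1/2$ and $|J'|\le C$, and therefore
\begin{equation}\label{eq:bounded}
 \frac1{J(t)}\int_{(t,\ell]}s^{-1/2}\,d\omega\le C
\end{equation}
uniformly in $y$ and $t$. So $\eta$ is still bounded, and \eqref{eq:dual} remains valid.

\begin{proposition}\label{prop:reduction}
There is a smooth harmonic function $u$ with $\int_{\partial M}u^2=1$ such that, for the weight \eqref{eq:Gamma} and $w=u+ru'$,
\[
 4\sigma_1\ge4+\mu\int_{\partial M}\left[\int\frac{4s}{r}w^2\,d\omega
 +\int_0^\ell\Bigl(\frac{2(m+1)}{m-1}\zeta u''^2-\eta^2\Bigr)J\,dt\right]dA.
\]
\end{proposition}

\begin{proof}
Let $\mathcal V$ be the plane spanned by the constants and one eigenfunction for $\sigma_1$. The weights $\Gamma_j=2s(s+1/j)^{-1/2}$ are smooth and vanish at $t=0$. Since $D_{\Gamma_j}$ is linear, there is $u_j\in\mathcal V$ with $\int_{\partial M}u_j^2=1$ and $\int_MD_{\Gamma_j}[u_j]=0$. A subsequence converges smoothly to some $u\in\mathcal V$, and $\int_M|\nabla u|^2\le\sigma_1$.

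For $t>0$ we have $\Gamma_j\to\Gamma$ and $\Gamma_j'\to\Gamma'$, with
\[
 0\le\Gamma_j\le\Gamma,\qquad 0\le\Gamma_j'\le2\Gamma',\qquad 0\le r(\Gamma_j^2)'\le4.
\]
By \eqref{eq:bounded}, the functions $\eta_{\Gamma_j}[u_j]$ are uniformly bounded and converge pointwise to $\eta_\Gamma[u]$. Lemma~\ref{lem:master} and dominated convergence give $4\sigma_1\ge\int_{\partial M}I_\Gamma[u]$.

By \eqref{eq:omega}, the first term of $I_\Gamma[u]$ equals $4u(0)^2+\int_0^\ell(4u^2/r)'J\,dt$. Put $\Phi=4sw^2/r$. As $w'=ru''$,
\[
 \Bigl(\frac{4u^2}r\Bigr)'+8suu''+r(4su'^2)'=\frac{4w^2}{r^2}+8swu''=\Phi'-\frac\Phi r.
\]
The claim now follows from \eqref{eq:ray}.
\end{proof}

\section{A one-dimensional inequality}\label{sec:1d}

The bracket in Proposition~\ref{prop:reduction} involves a single geodesic. To bound it we need an elementary estimate for the function
\begin{equation}\label{eq:Adef}
 A(t)=-\frac13+\frac{2t(1+2r)}{9s}+mt\Bigl(\frac13-\frac t{4s}\Bigr).
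\end{equation}

\begin{lemma}\label{lem:elementary}
For $m\ge2$ and $0<t<1$,
\[
 A\ge\frac{m-1}{3(m+1)}
 \qquad\text{and}\qquad
 \frac{rt^2}m+\frac{r^2(2s-t)^2}{A}<\frac{2(m+1)}{m-1}\,\zeta.
\]
\end{lemma}

\begin{proof}
The quotient $t/s$ is the logarithmic mean of $r$ and $1$, so $\sqrt r\le t/s\le(1+r)/2$. Thus
\[
 \frac ts=1-\frac t2-\lambda,\qquad 0\le\lambda\le\frac{(1-\sqrt r)^2}2=\frac{t^2}{2(1+\sqrt r)^2}.
\]
With $K=9m+16\ge34$, substitution in \eqref{eq:Adef} gives
\begin{equation}\label{eq:36}
 36\Bigl(A-\frac{m-1}{3(m+1)}\Bigr)=\frac{24}{m+1}+(3m-28)t+\frac K2t^2+(Kt-24)\lambda.
\end{equation}
If the last term is negative, then $t<3/4$ and hence $\lambda\le t^2/4$. Since $t(24-Kt)\le144/K$, that term is always at least $-36t/K>-1.1\,t$. By the arithmetic--geometric mean inequality, the right-hand side of \eqref{eq:36} is therefore at least
\[
 \Bigl(\sqrt{\frac{48K}{m+1}}+3m-29.1\Bigr)t.
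\]
For $m=2$ the square root is $\sqrt{544}>23.3$, and for $m\ge3$ it exceeds $\sqrt{432}>20.7$. The expression is positive in both cases, which proves the first inequality.

Since $s\ge t$ and $r$ is decreasing, $\zeta\ge2rt^2$. Moreover $0\le2s-t\le s+s^2/2$, and
\[
 e^{2s}-1-2s-\frac53\Bigl(s+\frac{s^2}2\Bigr)^2\ge s^2\Bigl(\frac13-\frac s3+\frac{s^2}4\Bigr)>0.
\]
By \eqref{eq:Gamma}, this gives $r^2(2s-t)^2\le\frac35\zeta$. The left-hand side of the second inequality is thus at most $\bigl(\frac1{2m}+\frac{9(m+1)}{5(m-1)}\bigr)\zeta$. Finally, $\frac1{2m}<\frac{m+1}{5(m-1)}$.
\end{proof}

\begin{proposition}\label{prop:1d}
Let $u$ be smooth on $[0,\ell]$, let $w=u+ru'$, and define $\eta$ by \eqref{eq:eta} and \eqref{eq:Gamma}. Then
\[
 \int_0^\ell\eta^2J\,dt\le u(0)^2+\int\frac{4s}rw^2\,d\omega+\frac{2(m+1)}{m-1}\int_0^\ell\zeta u''^2J\,dt,
\]
and the inequality is strict if $u(0)\ne0$.
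\end{proposition}

\begin{proof}
Put $\phi(t)=\int_0^t\eta$ and $z=\phi/\sqrt s$. Writing $\eta^2=2\phi'\eta-\phi'^2$ and using \eqref{eq:dual}, we get
\begin{equation}\label{eq:step1}
 \int_0^\ell\eta^2J\,dt=\int\frac{2zu}r\,d\omega+\int_0^\ell\bigl(4szu''-\phi'^2\bigr)J\,dt.
\end{equation}
The function $v=u-tu'$ satisfies $v(0)=u(0)$, $v'=-tu''$ and $u=rv+tw$. Define
\[
 Q=\frac1s\Bigl(1+\frac t{3r}\Bigr),\qquad
 \Psi=(v-z)^2+\frac tr\Bigl(\frac13-\frac t{4s}\Bigr)z^2.
\]
Note that $\Psi\ge0$, because $t\le s$. We have the pointwise bound
\begin{equation}\label{eq:step2}
 \frac{2zu}r=2zv+\frac{2tzw}r\le2zv+\frac{t^2z^2}{4sr}+\frac{4s}rw^2
 =v^2+Q\phi^2-\Psi+\frac{4s}rw^2.
\end{equation}
Since $\eta$ is bounded, $Q\phi^2$ is Lipschitz and vanishes at $t=0$. So \eqref{eq:omega} gives
\begin{equation}\label{eq:step3}
 \int(v^2+Q\phi^2-\Psi)\,d\omega\le u(0)^2+\int_0^\ell\Bigl(-2tvu''+Q'\phi^2+2Q\phi\phi'-\frac mr\Psi\Bigr)J\,dt.
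\end{equation}
Now combine \eqref{eq:step1}--\eqref{eq:step3} with $2Q\phi\phi'-\phi'^2\le Q^2\phi^2$ and the identity
\[
 r^2s\,(Q'+Q^2)=\frac13-\frac{2t(1+2r)}{9s}.
\]
We obtain
\[
 \int_0^\ell\eta^2J\,dt\le u(0)^2+\int\frac{4s}rw^2\,d\omega+\int_0^\ell PJ\,dt,
\]
where
\[
 P=2(2s-t)zu''-\frac A{r^2}z^2-2t(v-z)u''-\frac mr(v-z)^2.
\]
Completing the squares in $z$ and $v-z$, and using Lemma~\ref{lem:elementary}, we find
\[
 P\le\Bigl(\frac{r^2(2s-t)^2}A+\frac{rt^2}m\Bigr)u''^2\le\frac{2(m+1)}{m-1}\zeta u''^2.
\]
Equality throughout at a point $t>0$ forces $u''=0$, and then $z=v=0$. If $u(0)\ne0$, this cannot happen near $t=0$.
\end{proof}

\section{Thin balls with positive Ricci curvature and convex boundary}\label{sec:balls}

We turn to the examples, keeping the notation $m=n-1\ge2$. From here on a prime is the derivative of a function of one variable. A \emph{profile} is a pair $(h,b)$ of smooth even functions on an interval $[-L,L]$ such that $b>0$ on $[-L,L]$, $h>0$ on $(-L,L)$, $h(L)=0>h'(L)$, and
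\begin{equation}\label{eq:profile}
 -h''-(m-1)\frac{b''}{b}\,h=1.
\end{equation}
Our balls are fibred over $[-L,L]$ by thin capped cylinders, of length proportional to $h$ and radius proportional to $b$.

For $\delta>0$ and $\rho\ge0$ set
\[
 \psi(\rho)=\delta\log\cosh\frac\rho\delta,\qquad \varphi(\rho)=\delta\psi'(\rho)=\delta\tanh\frac\rho\delta.
\]
The metric $g_F=d\rho^2+\varphi^2g_{S^{m-1}}$ on $F=\RR^m$ is smooth. It has positive sectional curvature, and for $m=2$ it is Hamilton's cigar. Let $\tau$ be the smooth radial solution of $\Delta_F\tau=1$ with $\tau(0)=0$, so that $\tau'=\varphi^{1-m}\int_0^\rho\varphi^{m-1}$. By scaling and the exponential convergence of $\tanh$ to $1$,
\begin{equation}\label{eq:cigar}
 |\psi-\rho|+|\psi'\tau'-\rho|\le C_m\delta.
\end{equation}
Given a profile, put $k=h/b$. For small $\eps>0$ define
\begin{equation}\label{eq:metric}
\begin{gathered}
 \Omega=\{\psi(\rho)\le k(x)\}\subset[-L,L]\times F,\\
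 g=a^2dx^2+\eps b^2g_F,\qquad a=1-\eps\,(mbb''+\delta)\,\tau.
\end{gathered}
\end{equation}
Using $\sqrt\psi$ as radial coordinate on $F$ identifies $\Omega$ with $\{(x,p)\in[-L,L]\times\RR^m:|p|^2\le k(x)\}$. Since $k/(L^2-x^2)$ is smooth and positive, $\Omega$ is diffeomorphic to $B^n$.

\begin{lemma}\label{lem:geometry}
There is a constant $C$, depending only on $m$ and the profile, with the following property. For each small $\delta>0$ and all sufficiently small $\eps>0$,
\[
 \Ric_g>0\quad\text{on }\Omega,\qquad \II\ge(1-C\delta)\sqrt\eps\;g_{\partial\Omega}.
\]
\end{lemma}

\begin{proof}
Fix $\delta$. The constants implicit in the $O$-terms may depend on $\delta$, and are uniform on $\Omega$.

The slices $x=\text{const}$ have unit normal $e_0=a^{-1}\partial_x$. They are umbilic, with principal curvature $\kappa=b'/(ab)$. Let a bar denote quantities intrinsic to a slice, and let $e$ be a unit vector tangent to it. The Riccati, Codazzi and Gauss equations give
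\begin{align*}
 \Ric(e_0,e_0)&=-m(e_0\kappa+\kappa^2)-\frac{\bar\Delta a}a=\frac\delta{b^2}+O(\eps),\\
 \Ric(e_0,e)&=-(m-1)\,e\kappa=O(\sqrt\eps),\\
 \Ric(e,e)&=\overline{\Ric}(e,e)-\frac{\bar\nabla^2a(e,e)}a-e_0\kappa-m\kappa^2=\overline{\Ric}(e,e)+O(1).
\end{align*}
As $\overline{\Ric}(e,e)$ is bounded below by a positive multiple of $1/\eps$, we get $\Ric_g>0$ for small $\eps$.

The boundary is the regular zero set of $G=\psi(\rho)-k(x)$. By continuity it suffices to consider its points with $\rho>0$. By rotational symmetry, the principal directions there are those tangent to $S^{m-1}$ and the meridian direction $T=\psi'\partial_x+k'\partial_\rho$. We have
\[
 |T|^2=a^2\psi'^2+\eps b^2k'^2\le1+O(\eps),\qquad |\nabla G|=\frac{|T|}{\sqrt\eps\,ab}.
\]
The principal curvature along $S^{m-1}$ is
\[
 \partial_\nu\log(b\varphi)=\frac1{|\nabla G|}\Bigl(\frac{\psi''}{\eps b^2}-\frac{k'b'}{a^2b}\Bigr).
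\]
Since $\psi''>0$, it is bounded below by a positive multiple of $\eps^{-1/2}$.

For the meridian direction, the components of $\nabla^2G$ in the coordinates $(x,\rho)$ are
\[
 G_{;xx}=-k''+\frac{k'a_x}a+\frac{\psi'aa_\rho}{\eps b^2},\qquad
 G_{;x\rho}=\frac{k'a_\rho}a-\frac{\psi'b'}b,\qquad
 G_{;\rho\rho}=\psi''-\frac{\eps bb'k'}{a^2}.
\]
Hence
\[
 ab\,\nabla^2G(T,T)=\psi'^2\bigl(B+O(\eps)\bigr)+k'^2\bigl(b\psi''+O(\eps)\bigr),
\]
where
\[
 B=-bk''-2b'k'-\Bigl(mb''+\frac\delta b\Bigr)\psi'\tau'.
\]
Now $-bk''-2b'k'=-h''+b''k$, and $|\psi'\tau'-k|\le C_m\delta$ on $\partial\Omega$ by \eqref{eq:cigar}. Equation \eqref{eq:profile} therefore gives $B\ge1-C_1\delta$, with $C_1$ independent of $\delta$. Comparing the coefficients of $\psi'^2$ and $k'^2$, we see that $ab\,\nabla^2G(T,T)\ge(1-2C_1\delta)|T|^2$ for small $\eps$. The meridian principal curvature then satisfies
\[
 \frac{\nabla^2G(T,T)}{|\nabla G|\,|T|^2}\ge\frac{(1-2C_1\delta)\sqrt\eps}{|T|}\ge(1-3C_1\delta)\sqrt\eps.\qedhere
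\]
\end{proof}

\section{The extremal profile and its Rayleigh quotient}\label{sec:profile}

Let $q\not\equiv0$ be an odd Lipschitz function of $x$. The reflection $x\mapsto-x$ is an isometry of $(\Omega,g)$, so $q$ has zero boundary mean. Write the boundary as $\rho=R(x)$. Its meridian length element is at least $a\,dx$, and hence
\[
 \limsup_{\eps\to0}\frac{\sigma_1(\Omega,g)}{\sqrt\eps}\le
 \frac{\int_{-L}^Lq'^2b^m\int_0^{R(x)}\varphi^{m-1}\,d\rho\,dx}{\int_{-L}^Lq^2b^{m-1}\varphi(R(x))^{m-1}\,dx}.
\]
As $\delta\to0$, we have $R\to k$ uniformly, and $\varphi/\delta\to1$ boundedly on $\rho>0$. Thus
\begin{equation}\label{eq:rayleigh}
 \limsup_{\delta\to0}\,\limsup_{\eps\to0}\frac{\sigma_1(\Omega,g)}{\sqrt\eps}\le
 \frac{\int_{-L}^Lq'^2\,h\,b^{m-1}\,dx}{\int_{-L}^Lq^2\,b^{m-1}\,dx}.
\end{equation}
The best solutions of \eqref{eq:profile} are not profiles, because $b$ vanishes at the endpoints. The next lemma repairs this.

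\begin{lemma}\label{lem:truncate}
Let $h,b$ be smooth, positive and even on $(-L_0,L_0)$. Suppose that they satisfy \eqref{eq:profile}, and that $h'/h\le b'/b<0$ on $(0,L_0)$. Then for each $x_0\in(0,L_0)$ there is a profile which agrees with $(h,b)$ on $[-x_0,x_0]$.
\end{lemma}

\begin{proof}
Let $\chi$ be even and compactly supported in $(-L_0,L_0)$, with $0\le\chi\le1$ and $\chi=1$ on $[-x_0,x_0]$. Solve on $\RR$ the linear equations
\[
 \tilde b''=\chi\frac{b''}b\,\tilde b,\qquad \tilde h''=-1-(m-1)\chi\frac{b''}b\,\tilde h,
\]
with the same initial data at $0$ as $b$ and $h$. The solutions are even, agree with $b$ and $h$ on $[-x_0,x_0]$, and satisfy \eqref{eq:profile} wherever $\tilde b>0$.

Suppose first that $\chi$ is the indicator function of $[-x_0,x_0]$. For $x>x_0$ we then have
\[
 \frac{\tilde h(x)}{h(x_0)}=1+\frac{h'(x_0)}{h(x_0)}(x-x_0)-\frac{(x-x_0)^2}{2h(x_0)}
 <1+\frac{b'(x_0)}{b(x_0)}(x-x_0)=\frac{\tilde b(x)}{b(x_0)}.
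\]
So $\tilde h$ has a first positive zero, this zero is simple, and $\tilde b$ is positive up to and including it. If smooth cutoffs decrease to the indicator function, the corresponding solutions converge in $C^1$ on compact sets. These properties therefore persist for some smooth $\chi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For (i), we rescale so that $c=1$. As explained in Section~\ref{sec:formulas}, we may assume $\max t<1$. The function $u$ of Proposition~\ref{prop:reduction} is nonzero on a subset of $\partial M$ of positive measure. Proposition~\ref{prop:1d} therefore gives
\[
 4\sigma_1>4-\mu\int_{\partial M}u^2=4-\frac{n-2}{n-1}=\frac{3n-2}{n-1}.
\]

For (ii), use the parameter $\alpha\in(-\pi/2,\pi/2)$ and set
\begin{equation}\label{eq:model}
 x=\sqrt{2m}\int_0^\alpha\cos^{n/2}\alpha'\,d\alpha',\qquad h=\cos^n\alpha,\qquad b=\cos\alpha,\qquad q=\sin\alpha.
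\end{equation}
Then $x$ ranges over a bounded interval $(-L_0,L_0)$. Differentiation with respect to $x$ gives
\[
 -h''=\frac n{2m}\Bigl(1-\frac{n-2}2\tan^2\alpha\Bigr),\qquad
 -\frac{b''}bh=\frac1{2m}\Bigl(1+\frac n2\tan^2\alpha\Bigr),\qquad
 hq'^2=\frac{\cos^2\alpha}{2m}.
\]
Since $m-1=n-2$, equation \eqref{eq:profile} holds. Also $h'/h=nb'/b<b'/b<0$ for $x>0$. With $p=m-1+n/2=(3m-1)/2$, integration by parts yields
\[
 \frac{\int q'^2hb^{m-1}\,dx}{\int q^2b^{m-1}\,dx}
 =\frac1{2m}\,\frac{\int_{-\pi/2}^{\pi/2}\cos^{p+2}\alpha\,d\alpha}{\int_{-\pi/2}^{\pi/2}\sin^2\alpha\cos^p\alpha\,d\alpha}
 =\frac{p+1}{2m}=\frac{3n-2}{4(n-1)}.
\]
Choose $x_0<L_0$ so that the same quotient, with both integrals taken over $[-x_0,x_0]$, is less than $\beta$. Take the profile given by Lemma~\ref{lem:truncate}, and continue $q$ by constants outside $[-x_0,x_0]$. The right-hand side of \eqref{eq:rayleigh} is then less than $\beta$. Now choose $\delta$, and then $\eps$, small enough. By Lemma~\ref{lem:geometry}, the metric $(1-C\delta)^2\eps\,g$ on $\Omega\cong B^n$ has positive Ricci curvature, principal curvatures at least $1$, and $\sigma_1<\beta$.
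\end{proof}

\begin{remark}
By \cite{XiaXiong}, these metrics must have some negative sectional curvature. It occurs on the plane spanned by $\partial_x$ and $\partial_\rho$, whose curvature in the metric \eqref{eq:metric} is
\[
 -\frac{b''}b+\frac{(mbb''+\delta)\tau''}{b^2}+O(\eps).
\]
On the cylindrical part $\rho\gg\delta$ of the fibres this is close to $(n-2)b''/b$, which is negative for \eqref{eq:model}.
\end{remark}

\begin{proof}[Proof of Proposition~\ref{prop:FL}]
Let $m=2$. The reflection of $F=\RR^2$ in a line through the origin induces an isometry of $(\Omega,g)$. Its fixed set
\[
 \Sigma=\{(x,\rho)\in[-L,L]\times\RR:\ |\rho|\le R(x)\}
\]
is a properly embedded totally geodesic disk, with induced metric $a^2dx^2+\eps b^2d\rho^2$. The reflection fixes $\nu$ along $\partial\Sigma$, so $\Sigma$ is orthogonal to $\partial\Omega$. The computation leading to \eqref{eq:rayleigh} now gives, for odd $q$,
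\[
 \limsup_{\delta\to0}\,\limsup_{\eps\to0}\frac{\sigma_1(\Sigma)}{\sqrt\eps}\le\frac{\int q'^2h\,dx}{\int q^2\,dx}.
\]
On $(-1,1)$ take $h=b=(1-x^2)/4$ and $q=x$. The hypotheses of Lemma~\ref{lem:truncate} hold, and the quotient on the right equals $1/2$. We conclude by truncating and rescaling as in the proof of Theorem~\ref{thm:main}(ii).
\end{proof}

\end{document}
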